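\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks]{hyperref}
\def\R{\mathbb{R}}
\def\eps{\varepsilon}
\def\pa{\partial}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Per}{Per}
\newcommand{\loc}{\mathrm{loc}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[Fractional overdetermined problems in arbitrary epigraphs]{On fractional overdetermined problems\\ in arbitrary epigraphs:\\ minimality, flatness and rigidity results}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Serrin's overdetermined problem for $(-\Delta)^s$, with a nonlinearity of Allen--Cahn type, in an arbitrary locally $C^{1,\beta}$ epigraph of $\R^N$. We prove that the domain is a half-space if $s\ge1/2$ and $N\le 8$. For $s<1/2$ the same holds whenever the fractional perimeter has no singular minimizing cones in $\R^{N-1}$.

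Nothing is assumed on the graph at infinity, and the solution is not assumed to be monotone. In every dimension, a non-flat epigraph carrying a solution must blow down to a cylinder over a singular minimizing cone.
\end{abstract}

\maketitle

\section{Introduction}

Serrin \cite{Ser} proved that balls are the only smooth bounded domains in which $-\Delta u=f(u)$ has a positive solution with zero Dirichlet and constant Neumann data. Berestycki, Caffarelli and Nirenberg \cite{BCN} raised the corresponding question for unbounded domains. For epigraphs it is an analogue of the Bernstein problem: must the domain be a half-space? We address this question for the fractional problem
\begin{equation}\label{P}
\begin{cases}
(-\Delta)^s u=f(u),\quad u>0&\text{in }\Omega,\\
u=0&\text{in }\R^N\setminus\Omega,\\
\pa_\nu^s u=\alpha&\text{on }\pa\Omega,
\end{cases}
\end{equation}
where $s\in(0,1)$, $N\ge2$, $\alpha$ is a constant, and
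\begin{equation}\label{Om}
\Omega=\{x=(x',x_N):x_N>\varphi(x')\},\qquad\varphi\in C^{1,\beta}_\loc(\R^{N-1})\text{ for some }\beta>0 .
\end{equation}
Here $\nu$ is the inner unit normal and $\pa^s_\nu u(x)=\lim_{t\to0^+}t^{-s}u(x+t\nu)$. Solutions are always continuous in $\R^N$ and classical in $\Omega$. We assume that, for some $\delta_0>0$ and $0<t_0<t_1<1$:
\begin{itemize}
\item[($f1$)] $f$ is locally Lipschitz, positive in $(0,1)$ and negative in $(1,\infty)$;
\item[($f2$)] $f(t)\ge\delta_0t$ in $[0,t_0]$;
\item[($f3$)] $f'\le-\delta_0$ a.e.\ in $(t_1,1)$.
\end{itemize}
These are the conditions of \cite{BCN,DSV}, with the strict sign in $(1,\infty)$ and the usual nondegeneracy at $t=1$. The model cases are $t-t^3$ and $t-t^2$. We obtain:
\begin{itemize}
\item rigidity of \eqref{P} in arbitrary epigraphs, in low dimension;
\item a description of the possible non-flat epigraphs, in every dimension;
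\item minimality of all blow-downs of $\Omega$, and rigidity of asymptotically flat epigraphs.
\end{itemize}

\subsection{Rigidity in arbitrary epigraphs}

We call a set $E\subset\R^m$ \emph{minimizing} if it minimizes, under compactly supported perturbations, the classical perimeter when $s\ge1/2$, and the fractional perimeter of \cite{CRS}, with kernel $|z|^{-m-2s}$, when $s<1/2$. A cone is \emph{singular} if it is not, up to null sets, empty, the whole space or a half-space. We denote by $g$ the bounded one-dimensional solution of $(-\Delta)^sg=f(g)$ in $(0,\infty)$ which is positive there and vanishes in $(-\infty,0]$. It is unique and increasing by \cite[Theorem 1.1]{DSV}, and it is constructed in Lemma \ref{L:mon}.

\begin{theorem}\label{T1}
Let $f$ satisfy $(f1)$--$(f3)$, let $\Omega$ be as in \eqref{Om}, and let $u$ be a bounded solution of \eqref{P}. Suppose that one of the following holds:
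\begin{itemize}
\item[($i$)] $s\in[1/2,1)$ and $N\le8$;
\item[($ii$)] $s\in(0,1/2)$ and there is no singular minimizing cone in $\R^{N-1}$.
\end{itemize}
Then $\Omega$ is a half-space and $u(x)=g(\dist(x,\R^N\setminus\Omega))$.
\end{theorem}

The condition in ($ii$) is the one under which the Bernstein theorem for nonlocal minimal graphs is known \cite{FiV}. It holds for $N\le3$ and all $s<1/2$ by \cite{SVcone}, and for $N\le8$ and $s$ close to $1/2$ by \cite{CV}. By the recent preprint \cite{Th}, it also holds for $N=4$ and all $s<1/2$.

For the fractional Laplacian, bounded and exterior domains were treated in \cite{FJ,SoV}. To our knowledge, the only previous rigidity result for \eqref{P} is due to Dipierro, Soave and Valdinoci \cite[Theorem 1.4]{DSV}, and it is our starting point. It requires $\varphi$ to be $C^2$, globally Lipschitz and flat at infinity, in the sense that $\varphi(x'+p)-\varphi(x')\to0$ as $|x'|\to\infty$ for every $p$. The recent results of \cite{BGWW} concern the Dirichlet problem, again in globally Lipschitz epigraphs.

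For $s=1$, the flatness condition of \cite{BCN} was removed by Farina and Valdinoci \cite{FV} for $N\le 3$, and by Wang and Wei \cite{WW} for all $N$; see also \cite{RRS,BF}. Wang and Wei also treated arbitrary epigraphs for $N=2$, and for $N\le8$ under the assumption $\pa_{x_N}u>0$. Theorem \ref{T1} is the nonlocal counterpart of that result, without the monotonicity assumption. For $s=1$ the bound $N\le8$ is sharp, by del Pino, Pacard and Wei \cite{DPW}. We expect the same for $s\ge1/2$, but we do not construct counterexamples here.

\subsection{Non-flat epigraphs in any dimension}

Theorem \ref{T1} is a consequence of the following alternative.

\begin{theorem}\label{T2}
Let $s\in(0,1)$, $N\ge2$, and let $f$, $\Omega$, $u$ be as in the first sentence of Theorem \ref{T1}. Then either $\Omega$ is a half-space and $u=g(\dist(\cdot,\R^N\setminus\Omega))$, or there are $r_k\to\infty$ and a singular minimizing cone $\mathcal C\subset\R^{N-1}$ such that $r_k^{-1}\Omega\to\mathcal C\times\R$ in $L^1_\loc$.
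\end{theorem}

\begin{corollary}\label{C}
In every dimension, the first alternative holds if $\varphi(x')\ge-C(1+|x'|)$ for all $x'$, or if $\varphi(x')\le C(1+|x'|)$ for all $x'$.
\end{corollary}

In particular, \eqref{P} has no bounded solution in a coercive epigraph.

\subsection{Two results of independent interest}

A \emph{blow-down} of $\Omega$ is an $L^1_\loc$ limit of sets $r_k^{-1}(\Omega-x_k)$, with $r_k\to\infty$ and arbitrary $x_k\in\R^N$. The next two statements hold under the assumptions of Theorem \ref{T2}.

\begin{theorem}\label{T3}
We have $\alpha=\lim_{t\to0^+}t^{-s}g(t)$, and every blow-down of $\Omega$ is minimizing.
\end{theorem}

\begin{theorem}\label{T4}
If $r_k^{-1}\Omega$ converges in $L^1_\loc$ to a half-space for some $r_k\to\infty$, then $\Omega$ is a half-space and $u=g(\dist(\cdot,\R^N\setminus\Omega))$.
\end{theorem}

For entire solutions of the Allen--Cahn equation, the analogues are the $\Gamma$-convergence theorem of \cite{SVgamma}, and the flatness theorems of Savin \cite{S1,S2,S3} and of Dipierro, Serra and Valdinoci \cite{DSeV}. They do not apply to \eqref{P}, which is a free boundary problem with a discontinuous potential. Moreover, $\pa\Omega$ has no uniform regularity, and $u$ is not known to be monotone or minimizing. The proofs rest on three ideas.

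First, we trap $u$ between two monotone solutions $u_-\le u\le u_+$ of the Dirichlet problem in the same domain. Each satisfies half of the Neumann condition, and is therefore a one-sided minimizer. This uses the calibration of a monotone solution by its translates, due to \cite{AAC} and, in the fractional setting, to \cite{CEF}. Here the calibration acquires a boundary term of Pohozaev type, cf.\ \cite{RS2}.

Second, we also calibrate curved copies of the profile $g$; compare \cite{CEF2}. Then only the \emph{average} of their error across the interface matters. No corrector is needed, and the regimes $s<1/2$, $s=1/2$ and $s>1/2$ are treated together.

Third, we prove Theorem \ref{T4} without the Harnack inequality for flat interfaces on which \cite{S1,S2,S3,DSeV} are based. If the flatness, measured uniformly in the center, decays more slowly than a small power, then a suitable choice of scales gives compactness for free, and we reach a contradiction. A power decay, in turn, suffices to start a sliding argument.

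\medskip
\noindent\textbf{Basic definitions and notations:} we fix $f$, $\Omega$, $u$ as above, and constants $c,C>0$ may depend on them. We write $n=N-1$, $A^c=\R^N\setminus A$, $d(x)=\dist(x,\Omega^c)$, and $B'_r$ for balls of $\R^n$. We set
\[
Lv(x)=(-\Delta)^sv(x)=PV\!\!\int (v(x)-v(y))K(x-y)\,dy,\qquad K(z)=c_{N,s}|z|^{-N-2s},
\]
and we denote by $L_\delta$ the operator with kernel $K_\delta=K\chi_{\{|z|>\delta\}}$. Also, $[v]^2=\frac12\iint(v(x)-v(y))^2K(x-y)$. The natural energy per unit volume at scale $r$ is
\[
\eta(r)=\frac1r\int_0^r(1+t)^{-2s}dt .
\]
For large $r$ it is comparable to $r^{-2s}$, $r^{-1}\log r$ or $r^{-1}$, according as $s<1/2$, $s=1/2$ or $s>1/2$. The function $\eta$ decreases, $r\eta(r)$ increases, and
\begin{equation}\label{eta}
\eta(r)\ge cr^{-2s},\qquad \eta(R)\le C(r/R)^s\eta(r)\qquad\text{for }1\le r\le R .
\end{equation}
We put $\omega_R(x)=(1+R-|x|)^{-2s}\chi_{B_R}(x)$, so that $\int\omega_R\le CR^N\eta(R)$.

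\medskip
\noindent\textbf{Organization of the paper:} Section \ref{S2} concerns the Dirichlet problem, Section \ref{S3} the calibration, and Section \ref{S4} the density estimates. Section \ref{S5} contains a curvature inequality, which is used both in Section \ref{S6}, for Theorem \ref{T3}, and in Section \ref{S7}, for Theorem \ref{T4}. The remaining statements are proved in Section \ref{S8}.

\section{The Dirichlet problem in an arbitrary epigraph}\label{S2}

A \emph{Dirichlet solution} is a bounded function satisfying the first two lines of \eqref{P}. By \cite[Proposition 1.1 and Theorem 1.2]{RS3}, such a function $v$ is in $C^s_\loc(\R^N)$, and $v/d^s$ extends continuously to $\pa\Omega$. The rescaled interior Schauder estimates \cite[Section 2]{RS1} then give, for a small $\sigma>0$ and $x$ in any bounded subset of $\Omega$,
\begin{equation}\label{sec}
|2v(x)-v(x+z)-v(x-z)|\le Cd(x)^{-s-\sigma}|z|^{2s+\sigma}\qquad\text{if }|z|\le d(x)/2 .
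\end{equation}

We use the maximum principle in the following form.
\begin{itemize}
\item[(MP)] Let $z$ be bounded and continuous, with $\sup z>0$ and $Lz$ classically defined in $\{z>0\}$. Then there are points $y_j$ with $z(y_j)\to\sup z$ and $\liminf Lz(y_j)\ge0$.
\end{itemize}
To see this, add to $z$ a small smooth bump centered at an almost maximum point, so that the maximum is attained.

Fix a smooth function $H$ with $H=1$ in $(-\infty,0]$, $0<H<1$ in $(0,\infty)$, and $H(t)=t^{-2s}$ for large $t$. For $R\ge A\ge1$ let $\psi(x)=H\big((R^2-|x|^2)/(AR)\big)$. Then $\psi=1$ outside $B_R$, and
\begin{equation}\label{psi}
|L\psi|\le CA^{-2s}\psi,\qquad\psi\le C_A\,\omega_R\qquad\text{in }B_R,
\end{equation}
with $C$ independent of $A$ and $R$. Indeed, by scaling we may take $A=1$. If $t=R-|x|>0$, then $|D^2\psi|\le C(1+t)^{-2}$ in $B_{(1+t)/4}(x)$, and $0\le\psi\le1$ everywhere. Hence $|L\psi(x)|\le C(1+t)^{-2s}$.

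\begin{lemma}\label{L:dec}
Every Dirichlet solution satisfies $0<1-v\le C(1+d)^{-2s}$.
\end{lemma}

\begin{proof}
By (MP) we have $f(\sup v)\ge0$, so $v\le1$. If $v(x)=1$, then $Lv(x)>0=f(1)$, which is impossible.

Choose $R_0$ so that the first Dirichlet eigenvalue $\lambda_1$ of $L$ in $B_{R_0}$ is less than $\delta_0$. Let $\phi_0$ be the positive eigenfunction with maximum $1$. We claim that
\begin{equation}\label{low}
v\ge t_0\phi_0(\cdot-x)\qquad\text{whenever }d(x)>R_0 .
\end{equation}
Otherwise $t\phi_0(\cdot-x)$ touches $v$ from below in $B_{R_0}(x)$ for some $t\in(0,t_0)$. At the contact point $f(v)\le\lambda_1v$, against ($f2$).

By \eqref{low}, ($f1$) and ($f3$), we have $L(1-v)+c(1-v)\le0$ in $\{d>R_0\}$. If $A$ is large, then $L\psi+c\psi\ge0$ in $B_R$. So if $d(x)>R+R_0$, comparison in $B_R(x)$ gives $1-v(x)\le\psi(0)\le CR^{-2s}$.
\end{proof}

For $\rho>0$ and a bounded continuous $v\ge0$, let
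\[
\mathcal A_\rho(v)=c'_{N,s}\,\rho^{-s}\int_{|z-e_N|>1}\frac{v(\rho z)}{(|z-e_N|^2-1)^s|z|^N}\,dz\in[0,\infty].
\]
Let $\tilde v$ be the $s$-harmonic replacement of $v$ in $B_\rho(\rho e_N)$. By the Poisson formula, for the right constant $c'_{N,s}$ we have $t^{-s}\tilde v(te_N)\to\mathcal A_\rho(v)$ as $t\to0^+$. Also, $\tilde v(\rho e_N)\le C\rho^s\mathcal A_\rho(v)$.

\begin{lemma}\label{L:poi}
Let $v$ be a Dirichlet solution. Choose coordinates in which a given point of $\pa\Omega$ is the origin, with inner normal $e_N$. Then $\pa^s_\nu v(0)\le\mathcal A_\rho(v)+C\rho^s$. If $B_\rho(\rho e_N)\subset\Omega$, then also $\mathcal A_\rho(v)\le\pa_\nu^sv(0)$.

Moreover $\alpha>0$, $u\le Cd^s$, and $u\in C^s(\R^N)$.
\end{lemma}

\begin{proof}
We have $0\le Lv\le C$ wherever $v>0$. The maximum principle gives
\begin{equation}\label{sub}
v\le\tilde v+C(\rho^2-|x-\rho e_N|^2)^s\qquad\text{in }B_\rho(\rho e_N),
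\end{equation}
and the analogous bound holds in any ball. If the ball lies in $\Omega$, then also $v\ge\tilde v$. This proves the first two claims, and that $\alpha>0$. Using the ball $B_{d(x)}(x)$ we get $u(x)\le C\alpha d(x)^s+Cd(x)^{2s}$. Since $u\le 1$, it follows that $u\le Cd^s$. The global H\"older bound follows from this and the interior estimates.
\end{proof}

\begin{lemma}\label{L:mon}
There are Dirichlet solutions $u_-\le u\le u_+$ which are nondecreasing in $x_N$. In particular,
\begin{equation}\label{neu}
\pa^s_\nu u_-\le\alpha\le\pa^s_\nu u_+\qquad\text{on }\pa\Omega .
\end{equation}
Also, the profile $g$ exists, $g\in C^s(\R)$, and $1-g(t)\le C(1+t)^{-2s}$ for $t\ge0$.
\end{lemma}

\begin{proof}
Let $M$ exceed the Lipschitz constant of $f$ in $[0,1]$. For a locally H\"older $v:\R^N\to[0,1]$, let $\mathcal Mv$ be the bounded solution of $(L+M)\mathcal Mv=f(v)+Mv$ in $\Omega$ which vanishes in $\Omega^c$. It exists by exhaustion and takes values in $[0,1]$. By (MP), it is unique and $\mathcal M$ preserves order. Since $\Omega+te_N\subset\Omega$ for $t\ge0$, the map $\mathcal M$ also preserves monotonicity in $x_N$, and $\mathcal M(u(\cdot+te_N))\le u(\cdot+te_N)$.

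As $\mathcal Mu=u$, the sequence $\mathcal M^k1$ decreases to a monotone solution $u_+\ge u$. Next, $v_0=\inf_{t\ge0}u(\cdot+te_N)$ is monotone and satisfies $\mathcal Mv_0\le v_0$. So $\mathcal M^kv_0$ decreases to a monotone solution $u_-\le u$.

Fix $x$ with $d(x)>R_0$ and put $z=t_0\phi_0(\cdot-x)$. Then $z\le\mathcal Mz$, and $z\le v_0$ by \eqref{low}. Hence $u_-\ge z$, and $u_->0$ in $\Omega$ by the strong maximum principle.

When the domain is $\{x_N>0\}$, the limit of $\mathcal M^k1\ge z$ depends only on $x_N$, and this gives $g$.
\end{proof}

\begin{lemma}\label{L:non}
There is $c>0$ such that $|\Omega\cap B_2(x)|\ge c$ for all $x\in\pa\Omega$.
\end{lemma}

\begin{proof}
By \cite[Lemma 2.6]{RS1} there is a bounded continuous function $\phi_1$ with the following properties: $\phi_1=0$ in $B_1$; $L\phi_1\ge1$ and $0\le\phi_1\le C_1(|x|-1)^s$ in $B_4\setminus\overline{B_1}$; $\phi_1\ge1$ outside $B_4$. Put $\vartheta=\alpha/(2C_1)$ and
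\[
W=\vartheta\rho^s\phi_1(\cdot/\rho)+\chi_{B_1^c}.
\]
Fix $\rho<1/8$ so small that $LW\ge\vartheta\rho^{-s}-C>\max_{[0,1]}f$ in $B_{4\rho}\setminus\overline{B_\rho}$.

Let $m=|\Omega\cap B_2(x)|$. Slide a ball of radius $\rho$ upwards along the vertical line through $x$, starting deep in $\Omega^c$, until it touches $\pa\Omega$ at a point $y$. Its center $z$ lies below $x$, so $|\Omega\cap B_2(z)|\le m$.

Apply \eqref{sub} to $u_+\le\chi_\Omega$ in small balls. We find that $\sup_{B_1(z)}u_+\to0$ as $m\to0$, uniformly in $x$. Thus, if $m$ is small, $u_+\le W(\cdot-z)$ outside the annulus $B_{4\rho}(z)\setminus\overline{B_\rho(z)}$. By comparison the same holds inside. Then $\pa_\nu^su_+(y)\le\alpha/2$, contradicting \eqref{neu}.
\end{proof}

\section{A calibration and the value of the Neumann datum}\label{S3}

Let $\Theta(t)$ be the value of $L_1[(x_N)_+^s]$ at $te_N$. We set
\[
\kappa=-\int_0^\infty\Theta(t)\,d(t^s),\qquad\Lambda=\kappa\alpha^2,\qquad F(t)=\int_0^tf,\qquad G(t)=\Lambda\chi_{\{t>0\}}-F(t).
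\]
The first integral converges, since $(x_N)_+^s$ is $s$-harmonic in $\{x_N>0\}$ and so $\Theta(t)=O(t^{s-2})$ at infinity. For bounded $v,w\ge0$ with $v-w$ compactly supported, the truncated energy of $v$ relative to $w$ is
\[
J_\delta(v|w)=\int(v-w)L_\delta w+\frac12\int(v-w)L_\delta(v-w)+\int\big(G(v)-G(w)\big).
\]

A \emph{leaf} is a bounded continuous function $w\ge0$, nondecreasing in $x_N$, such that $\{w>0\}$ is the epigraph of a $C^1$ function. Let $d_w=\dist(\cdot,\{w=0\})$. We call $w$ \emph{regular} on a compact set if, near that set: $w\in C^s$; $Lw$ is bounded in $\{w>0\}$; $w/d_w^s$ extends continuously to $\pa\{w>0\}$; and \eqref{sec} holds for $w$ and $d_w$.

We regard $\pa^s_\nu w$ as a function of $x'$. We write $\mathcal R_w(x',\lambda)$ for the value of $Lw-f(w)$ at the point of $\{x'\}\times\R$ where $w=\lambda$. This point is unique for a.e.\ $\lambda$ in the range.

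\begin{lemma}\label{L:cal}
Let $w$ be a leaf. Let $v\ge0$ be continuous, with $v\ge w$ or $v\le w$, and with $S=\operatorname{supp}(v-w)$ compact. Suppose that for some $T_0$ we have $w(x-T_0e_N)=0$ and $w(x+T_0e_N)\ge v(x)$ on $S$, and that $w$ is regular on $S+[-T_0,T_0]e_N$. Then
\[
\liminf_{\delta\to0}J_\delta(v|w)\ge\int\!\!\int_{w(x)}^{v(x)}\mathcal R_w(x',\lambda)\,d\lambda\,dx+\int\big(\chi_{\{v>0\}}-\chi_{\{w>0\}}\big)\big(\Lambda-\kappa(\pa_\nu^sw)^2\big)\,dx .
\]
\end{lemma}

\begin{proof}
\emph{Step 1) An inequality for the truncated kernel.} Suppose that $v\ge w$. Fix $x,y$ and put $a=w(x+te_N)$, $b=w(y+te_N)$, $A=v(x)$, $B=v(y)$, and
\[
\Psi(t)=\tfrac12\big(\max\{A,a\}-\max\{B,b\}\big)^2-\tfrac12(a-b)^2 .
\]
Then $\Psi(T_0)=0$. The first two terms of $J_\delta(v|w)$ add up to $\frac12\iint\Psi(0)K_\delta(x-y)$. As measures in $t$,
\[
d\Psi=-(a-b)\big(\chi_{\{a<A\}}da-\chi_{\{b<B\}}db\big)-(A-a)^+\chi_{\{b\ge B\}}db-(B-b)^+\chi_{\{a\ge A\}}da .
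\]
The last two terms are nonpositive. Drop them, integrate over $[0,T_0]$, and then integrate against $\frac12K_\delta(x-y)$. By symmetry and the substitution $\lambda=a$, we obtain
\begin{equation}\label{cal1}
J_\delta(v|w)\ge\int\!\!\int_{w(x)}^{v(x)}(L_\delta w)(x',\lambda)\,d\lambda\,dx+\int\big(G(v)-G(w)\big),
\end{equation}
where $L_\delta w$ is evaluated with the same convention as $\mathcal R_w$. If $v\le w$, the same computation for $-w(-x)$ and $-v(-x)$ gives \eqref{cal1} again.

\emph{Step 2) The limit $\delta\to0$.} Consider a vertical segment $x+[-T_0,T_0]e_N$ with $x\in S$. Let $x_0$ be its point on $\pa\{w>0\}$, let $\nu$ be the inner normal there, and let $q=\pa^s_\nu w(x_0)$. For $t>0$ put $e_\delta(t)=(L_\delta w-Lw)(x_0+te_N)$. On the segment, $d_w$ is comparable to $t$ and $w\le Ct^s$. The $C^s$ bound and \eqref{sec} give
\[
|e_\delta(t)|\le C\delta^{-s}\min\{1,(\delta/t)^{s+\sigma}\}.
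\]
Integrating along the segment, we get $\int|e_\delta|\,dw\le C$ and $\int_{t>M\delta}|e_\delta|\,dw\le CM^{-\sigma}$, uniformly for $x\in S$.

The functions $\delta^{-s}w(x_0+\delta y)$ are bounded by $C|y|^s$ and converge locally uniformly to $q(y\cdot\nu)_+^s$. Hence $\delta^se_\delta(\delta t)\to q\Theta(t\nu_N)$ and $\delta^{-s}w(x_0+\delta te_N)\to q(t\nu_N)^s$, uniformly for bounded $t$. So the measures $e_\delta\,dw$ concentrate at $t=0$, and
\begin{equation}\label{dirac}
\int e_\delta\,dw\to-\kappa q^2 .
\end{equation}
This mass enters the inner integral of \eqref{cal1} precisely when exactly one of $v(x)$, $w(x)$ vanishes. Dominated convergence in $x$ concludes the proof.
\end{proof}

Let $\alpha_0=\lim_{t\to0^+}t^{-s}g(t)$. Integration by parts shows that $\int\big(2g(t)-g(t+z)-g(t-z)\big)dg(t)=0$ for every $z$. Hence $\int L_\delta g\,dg=0$. Now $L_\delta g\to Lg$ uniformly in $[1,\infty)$, so \eqref{dirac} yields
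\begin{equation}\label{ham}
\kappa\alpha_0^2=F(1).
\end{equation}
In particular $\kappa>0$.

Since $\mathcal R_{u_\pm}=0$, and $u_-(\cdot+te_N)\to1$ locally uniformly as $t\to\infty$, Lemma \ref{L:cal} and \eqref{neu} give the following one-sided minimality.

\begin{corollary}\label{C:min}
Let $v$ be continuous. If $u_-\le v<1$ and $v-u_-$ has compact support, then $\liminf_{\delta\to0} J_\delta(v|u_-)\ge0$. If $0\le v\le u_+$ and $v-u_+$ has compact support, then $\liminf_{\delta\to0} J_\delta(v|u_+)\ge0$.
\end{corollary}

We shall often use it with a smooth function $w$, in one of two situations:
\begin{itemize}
\item[($-$)] $0\le w<1$ has compact support, $v=u_-$, $\zeta=(w-v)^+$, $\zeta'=(v-w)^+$;
\item[($+$)] $0\le w\le1$, $1-w$ has compact support, $v=u_+$, $\zeta=(v-w)^+$, $\zeta'=(w-v)^+$.
\end{itemize}
Take as competitor $\max\{v,w\}$ in the first case and $\min\{v,w\}$ in the second. Expand $J_\delta$ using $\zeta\zeta'=0$, and let $\delta\to0$. In both cases we find
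\begin{equation}\label{cac}
\frac12[\zeta]^2+\iint\zeta(x)\zeta'(y)K(x-y)\le\int_{\{\zeta>0\}}\big((w-v)Lw+G(w)-G(v)\big).
\end{equation}

We fix two such functions for each large $R$. The first is $w_-=1-\psi$, with $A$ chosen in \eqref{psi} so that $|L\psi|\le\delta_0\psi$. The second, $w_+$, vanishes in $B_{R-1}$, equals $1$ outside $B_R$, and has $|D^2w_+|\le C$. Thus $|Lw_\pm|\le C\omega_R$ in $B_R$. The center of $B_R$ may be any point of $\R^N$.

\begin{lemma}\label{L:bal}
We have $\Lambda=F(1)$ and $\alpha=\alpha_0$.
\end{lemma}

\begin{proof}
Both $\Omega$ and $\Omega^c$ contain arbitrarily large balls. If $B_R\subset\Omega^c$, then \eqref{cac} with $w_-$ gives $0\le(\Lambda-F(1))|B_R|+CR^N\eta(R)$. If $B_{2R}\subset\Omega$, then \eqref{cac} with $w_+$ and Lemma \ref{L:dec} give $0\le(F(1)-\Lambda)|B_R|+CR^N\eta(R)$. Let $R\to\infty$ and recall \eqref{ham}.
\end{proof}

Consequently $G(0)=0$, while for $t\in(0,1]$ the value $G(t)=\int_t^1f$ is comparable to $(1-t)^2$.

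\section{Density estimates and compactness of blow-downs}\label{S4}

We adapt the method of Savin and Valdinoci \cite{SVdens}. For a bounded set $A$, let $\mathcal P(A)=\iint_{A\times A^c}K_1(x-y)$. Since $K_1$ is integrable, for every function $\zeta$ we have
\begin{equation}\label{Pz}
\mathcal P(A)\le2[\zeta]^2+C\int(\chi_A-\zeta)^2 .
\end{equation}

\begin{lemma}\label{L:iso}
If $|z|\le\ell$, then $|A\triangle(A+z)|\le C\mathcal P(A)/\eta(\ell)$. Moreover, $|A|\,\eta(|A|^{1/N})\le C\mathcal P(A)$.
\end{lemma}

\begin{proof}
The function $m(z)=|A\triangle(A+z)|$ is subadditive, and $\int mK_1=2\mathcal P(A)$. Let $M(\rho)=\sup_{|z|\le\rho}m(z)$. Averaging $m(z)\le m(y)+m(z-y)$ over $2\rho<|y|<3\rho$ gives $M(\rho)\le C\rho^{-N}\int_{\rho<|y|<4\rho}m$. Also $M(\ell)\le2(\ell/\rho)M(\rho)$ for $\rho\le\ell$. So for $\ell\ge2$,
\[
C\mathcal P(A)\ge\int_1^\ell M(\rho)\rho^{-1-2s}d\rho\ge cM(\ell)\eta(\ell).
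\]
The case $\ell<2$ follows from the case $\ell=2$. Finally, $\int|A\cap(A+z)|\,dz=|A|^2$, so $M(\ell)\ge|A|$ when $|B_\ell|=2|A|$.
\end{proof}

\begin{lemma}\label{L:quasi}
Let $Z=\{u_-\le t_1\}$. For every ball $B_R$ with $R$ larger than a fixed $R_1\ge2$,
\begin{gather}
\mathcal P(\Omega\cap B_R)\le C\int_\Omega\omega_R,\qquad\mathcal P(Z\cap B_R)\le C\int_Z\omega_R,\label{quasi}\\
\int_{B_R}|u_\pm-\chi_\Omega|\le CR^{N-s/2}.\label{L1}
\end{gather}
\end{lemma}

\begin{proof}
Use \eqref{cac} with $w_+$. Here $\{\zeta>0\}\subset\Omega\cap B_R$, and $\zeta=u_+$ in $B_{R-1}$. Therefore
\[
[\zeta]^2+\int_{\Omega\cap B_{R-1}}(1-u_+)^2\le C\int_\Omega\omega_R .
\]
As $\omega_R\ge c$ in $B_R\setminus B_{R-1}$, the first inequality in \eqref{quasi} follows from \eqref{Pz}.

Now use \eqref{cac} with $w_-$. At a point outside $Z$ where $\zeta>0$, we have $t_1<u_-<w_-<1$. There ($f3$) gives
\[
G(u_-)-G(w_-)\ge f(w_-)\zeta+\tfrac{\delta_0}2\zeta^2\ge\delta_0\psi\zeta+\tfrac{\delta_0}2\zeta^2\ge\zeta Lw_-+\tfrac{\delta_0}2\zeta^2 .
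\]
In $Z\cap B_R$ we simply use $|Lw_-|+G(w_-)\le C\omega_R$. Hence
\[
[\zeta]^2+\int_{Z^c}\zeta^2+\int_{Z\cap\{\zeta>0\}}G(u_-)\le C\int_Z\omega_R .
\]
We have $G(u_-)\ge c$ in $Z\cap\Omega$. In $Z\cap B_R\cap\{\zeta=0\}$ we have $\psi\ge1-t_1$, hence $\omega_R\ge c$. It follows that
\begin{equation}\label{Zo}
[\zeta]^2+\int_{Z^c}\zeta^2+|Z\cap\Omega\cap B_R|\le C\int_Z\omega_R .
\end{equation}
Since $1-\zeta=\psi$ in $B_R\setminus\Omega$, the second inequality in \eqref{quasi} follows from \eqref{Pz}.

Finally, $1-u_+\le1-u_-\le\zeta+\psi$. So \eqref{Zo} gives $\int_{\Omega\cap B_R}(1-u_\pm)^2\le CR^N\eta(R)\le CR^{N-s}$, which implies \eqref{L1}.
\end{proof}

\begin{proposition}\label{P:den}
There are $c,r_0>0$ such that $|B_r(x)\cap\Omega|\ge cr^N$ and $|B_r(x)\setminus\Omega|\ge cr^N$ for all $x\in\pa\Omega$ and $r\ge r_0$.
\end{proposition}

\begin{proof}
Let $A$ be $\Omega$ or $Z$, and let $m(r)=|A\cap B_r(x)|$. Then $m(R_1)\ge c$: for $\Omega$ this is Lemma \ref{L:non}, and for $Z$ it follows from $u_-\le u\le Cd^s$. Apply Lemma \ref{L:iso} and \eqref{quasi}, and average over $R\in(r,2r)$. This gives
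\[
m(r)\,\eta\big(m(r)^{1/N}\big)\le C\eta(r)\,m(2r)\qquad\text{for }r\ge R_1 .
\]
By \eqref{eta} and $m(r)\ge c$, we deduce $m(2r)\ge c\big(r^N/m(r)\big)^{s/N}m(r)$. Thus the ratio $m(r)/r^N$ does not decrease under doubling of $r$ when it is below a fixed threshold. In any case it drops by a factor of at most $2^N$. So it is bounded below for $r\ge R_1$. To pass from $Z$ to $\Omega^c$, note that $|Z\cap\Omega\cap B_r(x)|\le Cr^N\eta(r)$ by \eqref{Zo}.
\end{proof}

\begin{corollary}\label{C:cpt}
Every sequence $E_k=r_k^{-1}(\Omega-x_k)$ with $r_k\to\infty$ has a subsequence converging in $L^1_\loc$. The limit has an open representative $E$ such that $E$ and $E^c$ have positive lower density at each point of $\pa E$, and $\pa E_k\to\pa E$ locally in the Hausdorff sense. Compact subsets of $E$ eventually lie in $E_k$, and compact subsets of $\R^N\setminus\overline E$ eventually lie in $E_k^c$.
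\end{corollary}

\begin{proof}
Let $A=\Omega\cap B_R(x_k)$. By Lemma \ref{L:iso}, \eqref{quasi} and \eqref{eta}, $|A\triangle(A+z)|\le CR^N(\ell/R)^s$ whenever $|z|\le\ell$ and $1\le\ell\le R$. The Kolmogorov--Riesz theorem gives compactness.

Let $\Sigma$ be the set of points whose neighborhoods all meet both the limit and its complement in positive measure. Every point of $\Sigma$ is a limit of points of $\pa E_k$. Conversely, by Proposition \ref{P:den}, both phases have positive lower density at every cluster point of the sets $\pa E_k$. So these cluster points form $\Sigma$, and $|\Sigma|=0$. The claims follow, with $\pa E=\Sigma$.
\end{proof}

From now on, blow-downs are identified with these representatives.

\section{A curvature inequality at large scales}\label{S5}

We fix $\gamma=s/(2N+12)$. In this section $o(1)$ refers to the regime
\begin{equation}\label{reg}
r\to\infty,\qquad\eps\to0,\qquad\eps\ge r^{-\gamma}.
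\end{equation}
We write $\eta=\eta(r)$ and $T=\eps^2r$, so that $T\to\infty$. For functions on $\R^n$, we set $\mathcal DP=\Delta P$ if $s\ge1/2$, and
\[
\mathcal DP(\xi)=\int_{\R^n}\big(P(\xi+z')-P(\xi)-\nabla P(\xi)\cdot z'\big)K(z',0)\,dz'\qquad\text{if }s<1/2 .
\]
In the latter case $-\mathcal D$ is a positive multiple of $(-\Delta)^{s+1/2}$.

\subsection{Curved profiles}

Given $P\in C_c^\infty(\R^n)$ and $|\theta|\le1$, let
\[
V_\theta=\{x_N>\eps r(P(x'/r)+\theta)\}.
\]
For $V=V_\theta$, let $d_V$ be the signed distance to $\pa V$, positive in $V$. It is nondecreasing in $x_N$, and it is smooth in $\{|d_V|<3r\}$ when $\eps$ is small.

\begin{lemma}\label{L:err}
Let $\mathcal E=L(g\circ d_V)-f(g\circ d_V)$. Then $|\mathcal E|\le C\eps\eta$ in $\{0<d_V\le r\}$. Moreover, let $x_t$ be the point of $\{x'\}\times\R$ where $d_V=t$. Then, uniformly in $x'$,
\begin{equation}\label{avg}
\int_0^T\mathcal E(x_t)\,dg(t)=\eps\mu\big(\mathcal DP(x'/r)+o(1)\big),
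\end{equation}
where $\mu=\mu(\eps,r)$ is independent of $P$ and comparable to $\eta$.
\end{lemma}

\begin{proof}
Fix $x$ with $t=d_V(x)\in(0,r]$, and let $\xi=x'/r$. Use coordinates $z$ centered at $x$, rotated by an angle $O(\eps)$ so that $\nabla d_V(x)=e_N$. For $0<a\le2r$, the level set $\{d_V=a\}$ is parallel to $\pa V$, and it meets the $z_N$-axis orthogonally. Thus
\[
\{d_V>a\}=\{z_N>a-t+q_a(z')\},\qquad q_a(0)=0,\quad\nabla q_a(0)=0 .
\]
The formula for the second fundamental form of parallel hypersurfaces gives $|D^jq_a|\le C\eps r^{1-j}$ for $j=1,2,3$, and
\begin{equation}\label{qa}
D^2q_a(z')=\frac\eps r\Big(D^2P(\xi+z'/r)+O\big(\eps(1+|z'|/r)\big)\Big).
\end{equation}

Compare $g\circ d_V$ with the exact solution $g(t+z_N)$, writing $g(b)=\int\chi_{\{b>a\}}dg(a)$. The levels $a>2r$ contribute at most $C(1-g(2r))r^{-2s}\le Cr^{-4s}=o(\eps\eta)$. Hence
\[
\mathcal E(x)=\int_0^{2r}I(a)\,dg(a)+o(\eps\eta),\qquad I(a)=\int_{\R^n}\int_0^{q_a(z')}K(z',a-t+y)\,dy\,dz' .
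\]
The bounds below also show absolute convergence. Since $|q_a|\le C\eps\min\{|z'|^2/r,|z'|\}$,
\begin{equation}\label{Ia}
I(a)=\int_{\R^n}q_a(z')K(z',a-t)(1+O(\eps))\,dz',\qquad|I(a)|\le C\eps\Big(\frac{m(a-t)}r+r^{-2s}\Big),
\end{equation}
where $m(y)=\int_{|z'|<r}|z'|^2K(z',y)\,dz'$.

If $s<1/2$, then $m\le Cr^{1-2s}$. For $|y|\le2r$, $m(y)$ is comparable to $\log(2+r/|y|)$ if $s=1/2$, and to $|y|^{1-2s}$ if $s>1/2$. The probability measure $dg$ gives mass at most $C\ell^s$ to intervals of length $\ell$, and $s>2s-1$. So in all cases $\int_0^{2r} m(a-t)\,dg(a)\le Cr\eta$. This proves the first claim.

Let $s\ge1/2$. We expand $q_a$ to second order in $\{|z'|<r\}$. The cubic remainder and the region $\{|z'|>r\}$ both contribute $O(\eps r^{-2s})=o(\eps\eta)$. Therefore
\[
I(a)=\frac{\eps\,m(a-t)}{2nr}\big(\Delta P(\xi)+O(\eps)\big)+o(\eps\eta).
\]
This gives \eqref{avg} with $\mu=(2nr)^{-1}\int_0^T\!\int_0^{2r}m(a-t)\,dg(a)\,dg(t)$. Restricting to $a,t\in(0,1)$ shows that $\mu\ge c\eta$.

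Let $s<1/2$. By \eqref{qa}, the difference between $q_a(rz')/(\eps r)$ and $P(\xi+z')-P(\xi)-\nabla P(\xi)\cdot z'$ tends to zero locally uniformly. For $a,t\le T=o(r)$, dominated convergence in \eqref{Ia} gives $I(a)=\eps r^{-2s}(\mathcal DP(\xi)+o(1))$. Since $g(T)\to1$, \eqref{avg} holds with $\mu=r^{-2s}$.
\end{proof}

In particular, positive multiples of $g\circ d_V$ are leaves, regular on compact subsets of $\{d_V<r\}$. Indeed, the scaled Schauder estimates for $g$ are preserved under composition with $d_V$.

\subsection{The inequality}

We write $Q_\rho=B'_\rho\times(-\rho,\rho)$.

\begin{proposition}\label{P:cur}
Let $(r_k,\eps_k)$ satisfy \eqref{reg}. Let $r_kE_k$ be images of $\Omega$ under rigid motions, with $0\in\pa E_k$. Let $P\in C^\infty_c(\R^n)$ and $h\in C(\overline{B_2'})$ satisfy $P(0)=h(0)=0$, and set
\[
\mathcal T=\limsup_{k\to\infty}\frac1{\eps_kr_k^{2s}\eta(r_k)}\int_{Q_1^c}\big|\chi_{E_k}-\chi_{\{y_N>\eps_kP(y')\}}\big|\,\frac{dy}{|y|^{N+2s}} .
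\]
\begin{itemize}
\item[($i$)] If $h<P$ away from $0$, and $x_N\le\eps_k(h(x')+o(1))$ uniformly in $Q_2\setminus E_k$, then $\mathcal DP(0)\ge-C\mathcal T$.
\item[($ii$)] If $h>P$ away from $0$, and $x_N\ge\eps_k(h(x')-o(1))$ uniformly in $Q_2\cap E_k$, then $\mathcal DP(0)\le C\mathcal T$.
\end{itemize}
The constant $C$ does not depend on $P$ or $h$.
\end{proposition}

\begin{proof}
We may assume $\mathcal T<\infty$. We drop the index $k$ and use coordinates in which $\Omega=rE_k$; Corollary \ref{C:min} does not depend on the coordinates. Let $Q=Q_r$. Choose $\tau=C_0T^{-2s}$, with $C_0$ so large that $u_->1-\tau$ in $\{d\ge T\}$ and $g(T)\ge1-\tau/2$. By \eqref{reg} and \eqref{eta},
\begin{equation}\label{tau}
\tau\le Cr^{-s},\qquad\tau\le Cr^{4\gamma}\eta,\qquad\tau^2=o(\eps\eta).
\end{equation}

We prove ($i$). Fix $\rho\in(0,1/2)$, and then $\theta\in(0,\rho)$ with $\theta<\min_{\rho\le|\xi|\le1}(P-h)$. Put
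\[
V=V_{-\theta},\qquad w=(1-\tau)\,g\circ d_V,\qquad\zeta=(w-u_-)^+\chi_Q,\qquad D=(Q\cap V)\setminus\Omega .
\]

\emph{Step 1) Localization.} If $\zeta(x)>0$, then $x\in V$ and $d(x)<T=o(\eps r)$. So
\[
P(x'/r)-\theta<x_N/(\eps r)\le h(x'/r)+o(1).
\]
For large $k$, it follows that $D\subset\{\zeta>0\}\subset\{|x'|\le\rho r,\ |x_N|\le C\eps r\}$. In particular $\zeta$ is continuous.

The set $V$ contains a ball of radius $c\theta\eps r$ centered at $0\in\pa\Omega$. By Proposition \ref{P:den}, $|D|\ge c(\theta\eps r)^N$. Since $(N+5)\gamma<s/2$, this implies
\begin{equation}\label{small}
r^{N-s/2+4\gamma}=o(\eps|D|).
\end{equation}
By \eqref{L1}, \eqref{tau} and the decay of $1-g$,
\begin{equation}\label{close}
\int_{B_R}\big(|u_\pm-\chi_\Omega|+|w-\chi_V|\big)\le CR^Nr^{-s/2}\qquad\text{for all }R\ge r .
\end{equation}
In particular $\int\zeta=(1+o(1))|D|$.

\emph{Step 2) Comparison of energies.} The function $u_--w+\zeta$ is nonnegative in $Q$ and vanishes where $\zeta>0$. The potential terms cancel in the following sum, so
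\[
J_\delta(u_-+\zeta|u_-)+J_\delta(w-\zeta|w)=\int\zeta\,L_\delta(u_--w+\zeta)\le C\int\zeta\,\int_{Q^c}\frac{|u_--w|}{|y|^{N+2s}}\,dy .
\]
By \eqref{close}, replacing $|u_--w|$ with $|\chi_\Omega-\chi_V|$ changes the last integral by $O(r^{-2s-s/2})=o(\eps\eta)$. Replacing $V$ with $V_0$ changes it by at most $C\theta\eps r^{-2s}$. So the right-hand side is at most $C\eps\eta(\mathcal T+\theta+o(1))|D|$.

On the left, apply Corollary \ref{C:min} to the first term. Apply Lemma \ref{L:cal} to the second, with $T_0=C\eps r$. By Lemma \ref{L:bal}, $\Lambda=F(1)$ and $\kappa(\pa^s_\nu w)^2=(1-\tau)^2F(1)$. With $\Sigma=\{(x,\lambda):x\in Q,\ u_-(x)<\lambda<w(x)\}$, we get
\begin{equation}\label{main}
\iint_\Sigma\mathcal R_w+\big(1-(1-\tau)^2\big)F(1)|D|\ge-C\eps\eta(\mathcal T+\theta+o(1))|D| .
\end{equation}

\emph{Step 3) Averaging across the interface.} Let $\ell=(1-\tau)g(T)=1+O(\tau)$. At the level $\lambda=(1-\tau)g(t)$ we have
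\[
\mathcal R_w=(1-\tau)\mathcal E(x_t)+(1-\tau)f(g(t))-f\big((1-\tau)g(t)\big).
\]
On $\Sigma$ and on $D\times(0,\ell)$ only values $t\le C\eps r$ occur. There $|\mathcal R_w|\le C(\eps\eta+\tau)\le Cr^{4\gamma}\eta$. By \eqref{close}, these two sets differ by a set of measure at most $Cr^{N-s/2}$. By \eqref{small}, we may therefore replace $\Sigma$ with $D\times(0,\ell)$ in \eqref{main}. Now
\begin{multline*}
\int_0^\ell\mathcal R_w\,d\lambda+\big(1-(1-\tau)^2\big)F(1)\\
=(1-\tau)^2\int_0^T\mathcal E(x_t)\,dg(t)+\big(F(1)-F(\ell)\big)-(1-\tau)^2\big(F(1)-F(g(T))\big).
\end{multline*}
Since $f(1)=0$, the last two terms are $O(\tau^2)=o(\eps\eta)$. We use \eqref{avg}, divide by $\eps\mu|D|$, and let $k\to\infty$. This gives $\sup_{|\xi|\le\rho}\mathcal DP(\xi)\ge-C(\mathcal T+\theta)$. Letting $\rho\to0$ proves ($i$).

For ($ii$) we take
\[
V=V_\theta,\qquad w=(1+\tau)\,g\circ d_V,\qquad\zeta=(u_+-w)^+\chi_Q,\qquad D=(Q\cap\Omega)\setminus V .
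\]
We have $w\ge1$ in $\{d_V\ge T\}$. So $\zeta(x)>0$ forces $x\in\Omega$ and $d_V(x)<T$, and Step 1 goes through, using the density of $\Omega$. In Step 2 we add $J_\delta(u_+-\zeta|u_+)$ and $J_\delta(w+\zeta|w)$. This gives
\[
\iint_\Sigma\mathcal R_w+\big(1-(1+\tau)^2\big)F(1)|D|\le C\eps\eta(\mathcal T+\theta+o(1))|D|,
\]
where now $\Sigma=\{(x,\lambda):x\in Q,\ w(x)<\lambda<u_+(x)\}$. Step 3 is unchanged, with $-\tau$ in place of $\tau$.
\end{proof}

\section{Minimality of the blow-downs}\label{S6}

Here we prove Theorem \ref{T3}. The sign of the mean curvature is chosen so that it is positive for balls.

\begin{lemma}\label{L:vis}
Let $s\ge1/2$, let $E$ be a blow-down, and let $q\in\pa E$. Let $U$ be an open set, smooth near $q\in\pa U$. If, near $q$, $U$ is contained in $E$ or in $E^c$, then the mean curvature of $U$ at $q$ is nonnegative.
\end{lemma}

\begin{proof}
Suppose that $U\subset E$ near $q$ and that the claim fails. In suitable coordinates $q=0$, and locally $U=\{x_N>p(x')\}$ with $\nabla p(0)=0$ and $\Delta p(0)<0$. Let $h=\frac12D^2p(0)x'\cdot x'+\vartheta|x'|^2$, and let $P\in C_c^\infty$ equal $h+\vartheta|x'|^2$ in $B_3'$. We take $\vartheta>0$ so small that $\Delta P(0)<0$.

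For small $\eps$, we have $x_N\le\eps h(x')$ in $Q_3\setminus\eps^{-1}E$. Let $E_k\to E$ be as in Corollary \ref{C:cpt}, with scales $r_k$, and translated by $o(1)$ so that $0\in\pa E_k$. Take $\eps_j\to0$, and consider $\eps_j^{-1}E_{k_j}$ with scales $\tilde r_j=\eps_jr_{k_j}$. If $k_j\to\infty$ fast enough, these sets satisfy the hypotheses of Proposition \ref{P:cur}($i$). As $s\ge1/2$, we can also arrange that $\eps_j\tilde r_j^{2s}\eta(\tilde r_j)\to\infty$. Then $\mathcal T=0$, so $\Delta P(0)\ge0$, a contradiction. The other case follows in the same way from Proposition \ref{P:cur}($ii$).
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
The value of $\alpha$ is given by Lemma \ref{L:bal}. Let $E_k=r_k^{-1}(\Omega-x_k)\to E$. We show that the relevant perimeter of $E$ is locally finite, and that it does not decrease when a bounded set is added, or when a bounded set is removed. By submodularity of the perimeter, this implies that $E$ is minimizing.

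\medskip
\emph{Case 1) $s<1/2$.} Write $\mathcal I(A,B)=\iint_{A\times B}K(x-y)$. By \eqref{quasi} and Fatou's lemma, $E$ has locally finite fractional perimeter.

Let $A$ be a smooth bounded open set. Let $w$ be $(1-1/r_k)$ times a mollification, at scale $1$, of $\chi_{x_k+r_kA}$. In \eqref{cac} we use $G\ge0$ and $\int\zeta Lw\le\frac12[\zeta]^2+\frac12[w]^2$. This gives
\[
\iint\zeta(x)\zeta'(y)K(x-y)\le\frac12[w]^2+\int G(w)\le\frac12r_k^{N-2s}\mathcal I(A,A^c)+Cr_k^{N-1}.
\]
After rescaling, \eqref{L1} and Fatou's lemma yield $\mathcal I(A\setminus E,E\setminus A)\le\frac12\mathcal I(A,A^c)$.

A bounded set of finite fractional perimeter can be approximated by smooth bounded sets, in measure and in perimeter \cite{Lom}. So the last inequality holds for all bounded $A$. For $A\subset E^c$ it reads $\mathcal I(A,E)\le\mathcal I(A,E^c\setminus A)$, which says that adding $A$ does not decrease the perimeter. To remove sets, argue in the same way with $u_+$ and the mollification of $1-\chi_{x_k+r_kA}$.

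\medskip
\emph{Case 2) $s\ge1/2$.} We claim that
\begin{equation}\label{out}
\Per(E\cap A)\le\Per(A)\qquad\text{for every bounded set }A .
\end{equation}
Let $A\Subset B=B_R$ and $\lambda>0$. For a.e.\ $\rho>0$, the set $E^\rho=\{\dist(\cdot,E^c)>\rho\}$ has locally finite perimeter. Let $U$ minimize
\[
\Per(U;B_{R+1})+\lambda|U\cap B|\qquad\text{among sets with }E^\rho\subset U\subset E^\rho\cup B .
\]
Let $X$ be the support of $\chi_{U\cap B}$. We need two facts about $X$.

First, $X$ does not meet $\pa B\setminus\overline{E^\rho}$. Otherwise, cutting off a small cap of $B$ with a hyperplane would lower the volume without raising the perimeter.

Second, suppose that $X$ has an exterior tangent ball at a point $p\in B\setminus\overline{E^\rho}$. Then the tangent cones of $U$ at $p$ are minimizing and lie in a half-space, so they are half-spaces. By the regularity theory for almost minimizers \cite[Part III]{Mag} and Schauder estimates, $U$ is smooth near $p$, with mean curvature $-\lambda$.

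We now show that $\dist(X,E^c)\ge\rho/2$. Since $E_k$ is the epigraph of a continuous function, there is a least $t_k\ge0$ such that $\dist(X,(E_k-t_ke_N)^c)\ge\rho/2$. If $t_k=0$ infinitely often, we are done. Otherwise this distance equals $\rho/2$ for large $k$. A subsequence of $E_k-t_ke_N$ then converges to a blow-down $E'\supset E$ with $\dist(X,(E')^c)=\rho/2$.

Let $p\in X$ and $q\in\pa E'$ realize this distance. Since $E'\supset E$, we have $p\notin\overline{E^\rho}$, and so $p\in B$. The ball $B_{\rho/2}(q)$ is an exterior tangent ball at $p$. Hence $U+q-p$ is smooth near $q$, lies in $E'$ there, and has mean curvature $-\lambda$. This contradicts Lemma \ref{L:vis}.

Thus $E^\rho\subset U\subset E$ up to null sets. Comparing $U$ with $U\cup A$ and using submodularity, we get $\Per(U\cap A)\le\Per(A)+\lambda|A|$. Letting $\rho\to0$ and then $\lambda\to0$ proves \eqref{out}.

By \eqref{out}, $E$ has locally finite perimeter. If $\tilde E\supset E$ and $\tilde E\setminus E\Subset B_R$, the choice $A=\tilde E\cap B_R$ gives $\Per(E;B_R)\le\Per(\tilde E;B_R)$. The same proof applies to $\R^N\setminus\overline E$, sliding upwards.
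\end{proof}

\section{Rigidity of asymptotically flat epigraphs}\label{S7}

In this section we assume the hypothesis of Theorem \ref{T4} and prove that theorem. Given $x\in\pa E$, we say that $E$ is \emph{$\eps$-flat in $B_r(x)$ with normal $\nu$} if, within $B_r(x)$,
\[
\{(y-x)\cdot\nu>\eps r\}\subset E\subset\{(y-x)\cdot\nu\ge-\eps r\}.
\]
If $E$ is also $\eps'$-flat in $B_{r'}(\bar x)\supset B_r(x)$ with normal $\nu'$, then
\begin{equation}\label{tilt}
|\nu-\nu'|\le C(\eps+\eps'r'/r).
\end{equation}
For $x\in\pa\Omega$, let $\eps(x,r)$ be the least $\eps$ such that $\Omega$ is $\eps$-flat in $B_r(x)$. Put $\eps(r)=\sup_{x\in\pa\Omega}\eps(x,r)$.

\subsection{Uniform flatness}

\begin{lemma}\label{L:uni}
We have $\eps(r)\to0$ as $r\to\infty$.
\end{lemma}

\begin{proof}
We use the regularity theorem for flat minimizers; see \cite[Part III]{Mag} and \cite[Section 6]{CRS}. It provides $\eps_0,\beta_0,C>0$ such that a minimizing set which is $\eps_0$-flat in $B_R$ is $C(r/R)^{\beta_0}$-flat in $B_r$, for all $r<R$. By Corollary \ref{C:cpt} and Theorem \ref{T3}, a compactness argument gives $\vartheta\in(0,1)$ and $r_1$ such that
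\[
r\ge r_1,\quad\eps(x,r)\le\eps_0\qquad\Longrightarrow\qquad\eps(x,\vartheta r)\le\eps_0 .
\]
By hypothesis and Corollary \ref{C:cpt}, $\eps(x,r_k)\to0$ for each fixed $x\in\pa\Omega$. We iterate the implication downwards from $r_k$. So for all $x\in\pa\Omega$ and $r\ge r_1$ there is $r'\in[r,r/\vartheta]$ with $\eps(x,r')\le\eps_0$.

Consequently, every blow-down with centers on $\pa\Omega$ is $\eps_0$-flat in arbitrarily large balls centered at $0$. It is therefore a half-space. The lemma follows from Corollary \ref{C:cpt}.
\end{proof}

\subsection{Power decay of the flatness}

The choice of extremal scales in the next proof is in the spirit of the blow-up arguments in \cite{RS3}.

\begin{proposition}\label{P:pow}
We have $\eps(2^j)\le C2^{-\gamma j}$ for all $j\ge0$. Moreover, there is a unit vector $e$ such that
\begin{equation}\label{cone}
(y-x)\cdot e\le C(1+|y-x|)^{1-\gamma}\qquad\text{for all }x\in\overline\Omega,\ y\in\Omega^c .
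\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1) Choice of the scales.} Let $a_j=\max_{i\ge j}\eps(2^i)$, which tends to $0$ by Lemma \ref{L:uni}. Suppose that $2^{\gamma j}a_j$ is unbounded. Then for infinitely many $j$,
\[
2^{\gamma j}a_j=\max_{0\le i\le j}2^{\gamma i}a_i\ge1 .
\]
This property persists if $j$ is replaced by an index $i\ge j$ with $\eps(2^i)=a_j$. We thus obtain dyadic radii $r_k\to\infty$ such that $\eps_k=\eps(r_k)$ satisfies \eqref{reg}, and
\begin{equation}\label{peak}
\eps(\rho r_k)\le\eps_k\max\{1,\rho^{-\gamma}\}\qquad\text{for all dyadic }\rho\ge1/r_k .
\end{equation}
Choose $x_k\in\pa\Omega$ with $\eps(x_k,r_k)\ge\eps_k/2$. Let $E_k$ be $r_k^{-1}(\Omega-x_k)$, rotated so that it is $\eps_k$-flat in $B_1$ with normal $e_N$.

\emph{Step 2) Compactness.} By \eqref{peak} and \eqref{tilt}, for dyadic $\rho\ge1$ the normal of $E_k$ in $B_\rho$ is within $C\eps_k\log(2\rho)$ of $e_N$. Hence
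\begin{equation}\label{grow}
|y_N|\le C\eps_k(1+|y|)\log(2+|y|)\qquad\text{on }E_k\triangle\{y_N>0\}.
\end{equation}
Similarly, let $y\in\pa E_k\cap B_R$ and let $\rho\in[1/r_k,1]$ be dyadic. Then the normal in $B_\rho(y)$ is within $C_R\eps_k\rho^{-\gamma}$ of $e_N$. Hence
\[
|y_N-z_N|\le C_R\,\eps_k\big(|y-z|+1/r_k\big)^{1-\gamma}\qquad\text{for }y,z\in\pa E_k\cap B_R .
\]
Here $|y-z|\le|y'-z'|+C_R\eps_k$. By the Arzel\`a--Ascoli argument, along a subsequence there is a continuous $h:\R^n\to\R$, with $h(0)=0$, such that in each $Q_R$
\begin{equation}\label{lim}
\{y_N>\eps_k(h(y')+o(1))\}\subset E_k\subset\{y_N>\eps_k(h(y')-o(1))\}.
\end{equation}
Also $|h(y')|\le C(1+|y'|)\log(2+|y'|)$.

\emph{Step 3) The limit is linear.} Let $P\in C_c^\infty(\R^n)$ touch $h$ strictly at $0$ in $\overline{B_2'}$, from above or from below. By \eqref{lim} and \eqref{grow},
\[
\frac1{\eps_k}\int_{Q_1^c}\big|\chi_{E_k}-\chi_{\{y_N>\eps_kP(y')\}}\big|\frac{dy}{|y|^{N+2s}}\longrightarrow\int_{|y'|>1}\frac{|h-P|}{|y'|^{N+2s}}\,dy'=:\|h-P\| .
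\]
Indeed, the region outside $Q_R$ contributes $O(R^{-2s}\log R)$, uniformly in $k$. So Proposition \ref{P:cur} applies, with $\mathcal T=0$ if $s\ge1/2$ and $\mathcal T\le C\|h-P\|$ if $s<1/2$. The same holds at any other point of $\R^n$, after moving the origin to a point of $\pa E_k$ above it.

It follows that $\mathcal Dh=0$ in the viscosity sense. For $s\ge1/2$ this is immediate. For $s<1/2$, let $\phi$ be a test function touching $h$ at $0$, smooth in a small ball and equal to $h$ outside it. Approximate $\phi$ in $L^1((1+|y'|)^{-N-2s}dy')$ by admissible functions $P_j$ which equal $\phi\pm|y'|^2/j$ in a fixed neighborhood of $0$. Then $\mathcal DP_j(0)\to\mathcal D\phi(0)$ and $\|h-P_j\|\to0$, which gives the required sign of $\mathcal D\phi(0)$.

An entire solution of $\mathcal Dh=0$ with $|h|\le C(1+|y'|)^{1+b}$, for some $0<b<\min\{1,2s\}$, is affine. For $s<1/2$ this Liouville theorem is in \cite[Section 6]{CRS}. So $h$ is linear, and \eqref{lim} gives $\eps(x_k,r_k)=o(\eps_k)$. This contradiction proves the first claim.

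\emph{Step 4) The direction $e$.} By \eqref{tilt}, the normals of $\Omega$ in $B_{2^j}(z)$ converge, at rate $C2^{-\gamma j}$, to a vector $e$ which is independent of $z\in\pa\Omega$. Hence \eqref{cone} holds when $x$ or $y$ lies on $\pa\Omega$. In general, split the segment from $x$ to $y$ at a point of $\pa\Omega$.
\end{proof}

\subsection{Sliding}

We use the sliding method as in \cite{BCN,BHM}. Since $\pa\Omega$ is not uniformly regular, we enlarge a whole ball of translations at once, as in \cite{Caf}. This produces tangent balls of fixed size at the contact points.

\begin{proof}[Completion of the proof of Theorem \ref{T4}]
Let $\mathcal S$ be the closed set of all $p\in\R^N$ such that $u(\cdot+p)\ge u$. Fix $M$ such that $u>\max\{t_1,1/2\}$ in $\{d\ge M\}$. We first observe that
\begin{equation}\label{obs}
\text{if $u(x+p)\ge u(x)$ for all $x\in\Omega$ with $d(x+p)<M$, then $p\in\mathcal S$.}
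\end{equation}
Indeed, let $z=u-u(\cdot+p)$. Where $z>0$, we have $t_1<u(\cdot+p)<u<1$, and so $Lz\le-\delta_0z$. Then (MP) gives $z\le0$.

By \eqref{cone} and \eqref{obs}, $B_1(te)\subset\mathcal S$ for all large $t$. For such $t$, we claim that $B_t(te)\subset\mathcal S$. If not, there is a largest ball $\mathcal B=\overline{B_\rho(te)}\subset\mathcal S$, with $1\le\rho<t$. Note that $p\cdot e\ge t-\rho>0$ on $\mathcal B$. The constants below may depend on $\mathcal B$.

\medskip
\emph{Step 1) There is $\vartheta>0$ such that}
\begin{equation}\label{gain}
u(x+p)\ge(1+\vartheta)u(x)\qquad\text{if }p\in\mathcal B\text{ and }d(x)\le M+1 .
\end{equation}
Fix such $p$ and $x$, with $x\in\Omega$, and let $w=u(\cdot+p)-u\ge0$. By \eqref{cone}, there is an integer $m$, independent of $x$ and $p$, such that $u(y+mp)\ge1/2$ and $u(y-mp)=0$ for all $y\in B_1(x)$. So $\sum_{j=-m}^{m-1}w(y+jp)\ge1/2$. Therefore $\int_{B_R(x)}w\ge c$, with uniform $R$ and $c$.

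Let $\phi$ be a fixed smooth function with $0\le\phi\le1$, $\phi(0)=0$ and $\phi=1$ outside $B_1$. Put $z=w-\vartheta(u-\phi(\cdot-x))$. Then $z\ge0$ outside $\Omega\cap B_1(x)$. Suppose that $z$ has a negative minimum at $y\in\Omega\cap B_1(x)$. Then $0\le w(y)<\vartheta$ and $y+p\in\Omega$, so the equation gives $Lz(y)\ge-C\vartheta$. On the other hand,
\[
Lz(y)\le-\int z^+K(y-\cdot)\le-c\int_{B_R(x)}(w-\vartheta)^+\le-c'
\]
for small $\vartheta$, with $c'>0$ independent of $\vartheta$. This is a contradiction if $\vartheta$ is small. So $z(x)\ge0$, which is \eqref{gain}.

\medskip
\emph{Step 2) We have $\rho_0:=\dist(\Omega+te,\Omega^c)>\rho$.} Since $\Omega+p\subset\Omega$ for $p\in\mathcal B$, we have $\rho_0\ge\rho$. Suppose that $\rho_0=\rho$. Take pairs of points in $\Omega+te$ and $\Omega^c$ whose distance tends to $\rho$, and let $m_j$ be their midpoints. Let $y_j$ be a point of $\Omega^c$ nearest to $m_j$, and $x_j$ a point of $\overline\Omega$ nearest to $m_j-te$.

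Both of these distances are at most $\rho/2+o(1)$, while $|x_j+te-y_j|\ge\rho$. So both tend to $\rho/2$, and the points $x_j+te$, $m_j$, $y_j$ are asymptotically collinear. For large $j$, therefore, $\Omega$ has an interior tangent ball of radius $\rho/4$ at $y_j$ and an exterior one at $x_j$. The inner normals at $x_j$ and $y_j$ differ by $o(1)$, and $\dist(y_j-x_j,\mathcal B)\to0$.

Let $U_j$ and $W_j$ be the function $u$ written in coordinates centered at $x_j$ and at $y_j$ respectively, with inner normal $e_N$. We choose the two rotations to differ by $o(1)$. As $u\in C^s(\R^N)$, along a subsequence $U_j\to U$ and $W_j\to W$ locally uniformly. By \eqref{gain}, $W\ge(1+\vartheta)U$ in $B_1$.

Let $\delta$ be small. Lemma \ref{L:poi} and Fatou's lemma give $\mathcal A_\delta(W)\le\alpha$. The bound $u\le Cd^s$ and the exterior ball give $U_j(z)\le\min\{1,C_\delta|z|^{2s}\}$ outside $B_\delta(\delta e_N)$. This function is integrable against the kernel of $\mathcal A_\delta$. So Lemma \ref{L:poi} and dominated convergence give $\mathcal A_\delta(U)\ge\alpha-C\delta^s$. The values of $U$ outside $B_1$ contribute at most $C\delta^s$ to $\mathcal A_\delta(U)$. Hence
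\[
\alpha\ge\mathcal A_\delta(W)\ge(1+\vartheta)(\alpha-C\delta^s).
\]
Since $\alpha>0$, this is false for small $\delta$.

\medskip
\emph{Step 3) Conclusion.} Let $p\in\mathcal B$ and $x\in\Omega$ with $d(x+p)\le M+1$. Then $d(x)\le d(x+p)$, so \eqref{gain} applies. By Step 2, $d(x+p)\ge\rho_0-\rho$. By \eqref{cone}, $u\ge1/2$ on a unit ball at a fixed large distance from $x+p$. As $Lu\ge0$ in $\Omega$, the Poisson formula gives $u(x+p)\ge c$. Thus
\[
u(x+p)-u(x)\ge\frac\vartheta{1+\vartheta}\,u(x+p)\ge c''>0 .
\]
By uniform continuity and \eqref{obs}, $\mathcal S$ contains a neighborhood of $\mathcal B$. This contradicts the maximality of $\rho$, and proves the claim.

Letting $t\to\infty$, we find that $\mathcal S\supset\{p\cdot e\ge0\}$. So $u$ is a nondecreasing function of $x\cdot e$, and $\Omega$ is a half-space. By the uniqueness statement in \cite[Theorem 1.1]{DSV}, $u=g\circ d$.
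\end{proof}

\section{Rigidity in arbitrary epigraphs}\label{S8}

We need one more known fact: a nontrivial minimizing cone $\mathcal K\subset\R^N$ with $\mathcal K+e_N\subset\mathcal K$ is a half-space or a cylinder $\mathcal C\times\R$. This is proved in \cite{GMM} for the classical perimeter and in \cite[Proposition 3.1]{CFL} for the fractional one. In the cylindrical case, $\mathcal C$ is a minimizing cone in $\R^{N-1}$; see \cite[Chapter 28]{Mag} and \cite[Theorem 10.1]{CRS}.

\begin{proof}[Proof of Theorem \ref{T2}]
We may assume that $0\in\pa\Omega$. Let $E$ be a blow-down with centers $x_k=0$. Then $0\in\pa E$ and $E+te_N\subset E$ for $t\ge0$. By Theorem \ref{T3}, $E$ is minimizing.

By the monotonicity formula, $R_j^{-1}E$ converges to a nontrivial minimizing cone $\mathcal K$ for some $R_j\to\infty$; see \cite[Chapter 28]{Mag} and \cite[Lemma 2.2]{CFL}. Clearly $\mathcal K+e_N\subset\mathcal K$. By a diagonal argument, $r_k^{-1}\Omega\to\mathcal K$ for some $r_k\to\infty$. If $\mathcal K$ is a half-space, Theorem \ref{T4} gives the first alternative. Otherwise $\mathcal K=\mathcal C\times\R$ with $\mathcal C$ singular.
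\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
The second alternative of Theorem \ref{T2} is excluded by hypothesis in case ($ii$). In case ($i$) it is excluded because the classical perimeter has no singular minimizing cones in dimension at most $7$ \cite{Sim}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C}]
Suppose that $r_k^{-1}\Omega\to\mathcal C\times\R$. The lower bound on $\varphi$ gives $\mathcal C\times\R\subset\{x_N\ge-C|x'|\}$, so $\mathcal C$ is a null set. The upper bound shows in the same way that the complement of $\mathcal C$ is a null set. In neither case is $\mathcal C$ singular.
\end{proof}

\end{document}
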